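\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Gradient estimates across the sonic line]
{Gradient estimates across the sonic line and Liouville theorems for systems of mixed type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an interior gradient estimate for bounded $C^1$ solutions of genuinely non-linear $2\times2$ systems of mixed elliptic-hyperbolic type without closed rarefaction curves. It holds across the sonic line, and it gives a sharp $C^{2/3}$ bound and a Liouville theorem. For steady irrotational flows of a polytropic gas the estimate is unconditional and extends to solid walls. Hence every smooth flow in the whole plane is uniform, and the pressures of all smooth flows past a given profile have a common modulus of continuity.
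\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the quasi-linear system
\begin{equation}\label{sys}
A(U)U_t+B(U)U_x=0,
\end{equation}
where $U=(U^1,U^2)$ takes values in an open set $\mathcal O\subset\R^2$ and $A,B$ are real $2\times 2$ matrices of class $C^\infty$. The type of the system may change from one value of $U$ to another. We have two examples in mind. One is the steady irrotational flow of a gas. The other is the $p$-system
\begin{equation}\label{psys}
u_t=-v_x,\qquad v_t=(\sigma(u))_x,
\end{equation}
which is hyperbolic for $\sigma'<0$ and elliptic for $\sigma'>0$. With a cubic-like $\sigma$ it is Ericksen's model of an elastic bar \cite{E}. With $\sigma=u^2/2$ it says that $\frac13p^3+up+v$ is an integral of the Hamiltonian $\frac12p^2+u(t,x)$.

For these two kinds of $\sigma$, Bialy \cite{B} and Bialy and Mironov \cite{BM} proved that a $C^2$ solution of \eqref{psys} on the whole plane is constant if $u,v$ are periodic in $x$, or if $u$ is bounded and periodic in $x$. Their arguments use periodicity in both the hyperbolic and the elliptic zones. We show that the rigidity of bounded solutions has a local cause, common to general systems \eqref{sys}. Smooth solutions obey an interior estimate of the kind familiar for elliptic equations, however they move between the two zones.

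Let $P(U,\xi)=\det(\xi_1A(U)+\xi_2B(U))$. We always assume that this quadratic form in $\xi$ is non-zero for each $U$, and we denote its discriminant by $\Delta(U)$. A state $U$ is hyperbolic, sonic or elliptic according as $\Delta>0$, $\Delta=0$ or $\Delta<0$.

\begin{definition}
The system is \emph{genuinely non-linear} if $d_UP(U,\xi)(r)\ne0$ whenever $\xi,r\in\R^2\setminus\{0\}$ and $(\xi_1A+\xi_2B)r=0$. The integral curves of these vectors $r$ in $\{\Delta>0\}$ are the \emph{rarefaction curves}.
\end{definition}

At hyperbolic states this is the condition of Lax. At sonic states it says that $r$ is transversal to the curve $\Delta=0$. At elliptic states it says nothing. Below, $\Omega$ is any plane domain and $d_\Omega$ is the distance to $\partial\Omega$.

\begin{theorem}\label{main}
Let \eqref{sys} be genuinely non-linear and have no closed rarefaction curves. For each compact $K\subset\mathcal O$ there is a constant $C$ such that every $C^1$ solution $U:\Omega\to K$ satisfies
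\begin{equation}\label{est}
|\det DU|+|\Delta(U)|\,|DU|^2\le \frac{C}{d_\Omega^2}.
\end{equation}
\end{theorem}

There are no boundary conditions here, and nothing is assumed about the set where the solution is sonic.

\begin{theorem}\label{holder}
Under the same assumptions, a $C^1$ solution with values in $K$ on a disc of radius $2R$ satisfies
$$|U(z)-U(z')|\le C\left(|z-z'|/R\right)^{2/3}$$
on the concentric disc of radius $R$. In particular, every $C^1$ solution $U:\R^2\to K$ is constant.
\end{theorem}

For the $p$-system no bound on $v$ is needed, and the results are sharp.

\begin{theorem}\label{pthm}
Let $\sigma$ be smooth, with $\sigma''\neq0$ wherever $\sigma'\le0$.

1) For each compact interval $I$ there is $C$ such that every $C^1$ solution of \eqref{psys} on $\Omega$ with $u\in I$ satisfies
\begin{equation}\label{pest}
u_t^2+|\sigma'(u)|u_x^2\le C/d_\Omega^2.
\end{equation}

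2) A $C^1$ solution on $\R^2$ with bounded $u$ is constant. For $\sigma=u^2/2$ it suffices that $u=o(|t|+|x|^{2/3})$ at infinity.

3) For $\sigma=u^2/2$ there is a real analytic solution on $\R^2$ with $u_x\not\equiv0$ and $u=O(1+|t|+|x|^{2/3})$. The exponent $2/3$ in Theorem \ref{holder} cannot be increased.
\end{theorem}

We turn to gas dynamics. Fix the adiabatic exponent $\gamma>1$ and put $\kappa=(\gamma-1)/2$. A \emph{flow} is a $C^1$ vector field $\bu=q(\cos\theta,\sin\theta)$ with $\kappa q^2<1+\kappa$ and
$$
\operatorname{curl}\bu=0,\qquad \operatorname{div}(\rho\bu)=0,\qquad \rho=(1+\kappa-\kappa q^2)^{1/(2\kappa)}.
$$
The Mach number is given by $M^2=q^2/(1+\kappa-\kappa q^2)$, so the sonic speed is $q=1$. Flows may have stagnation points and may come arbitrarily close to vacuum. The subscripts $s$ and $n$ denote derivatives along $e_s=(\cos\theta,\sin\theta)$ and $e_n=(-\sin\theta,\cos\theta)$. Put
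$$G^2=q^2\theta_s^2+|1-M^2|\,q_s^2 .$$
Where $M<1$ this equals $|\det D\bu|$, which defines $G$ at stagnation points too.

\begin{theorem}\label{gas}
There is $C=C(\gamma)$ such that every flow in $\Omega$ satisfies
\begin{equation}\label{gest}
q^2|\nabla\theta|^2+|1-M^2|\,|\nabla q|^2=\bigl(1+|1-M^2|\bigr)G^2\le C/d_\Omega^2 .
\end{equation}
Hence all flows in $\Omega$ are uniformly bounded in $C^{2/3}_{\rm loc}(\Omega)$, and every flow in the whole plane is uniform.
\end{theorem}

\begin{theorem}\label{wall}
Let $\Gamma$ be a smooth open part of $\partial\Omega$, with $\Omega$ on one side of it, and let $S\subset\Omega\cup\Gamma$ be compact. There is $C=C(\gamma,\Omega,\Gamma,S)$ such that $G\le C$ on $S$ for every flow which is $C^1$ on $\Omega\cup\Gamma$ and tangent to $\Gamma$.

In particular, the speeds and pressures of all such flows past a given smooth closed profile are bounded in $C^{2/3}(\overline\Omega)$, independently of the state at infinity and of the circulation. Among flows with $M\le M_0$ the same is true of $\bu$.
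\end{theorem}

Thus smooth flows past a fixed profile cannot steepen into a shock, whichever parameters are varied.

Let us compare this with earlier work. For strictly hyperbolic systems, gradient bounds come from the Riccati equation of Lax \cite{L}. Gevirtz \cite{G} studied arbitrary classical solutions of such systems in plane domains, when the characteristics are orthogonal. Ancona, Marconi and Talamini \cite{AMT} proved a Liouville theorem for bounded isentropic weak solutions in the strictly hyperbolic case. For the classical theory of subsonic flows see \cite{Bers}. Compactness of subsonic-sonic flows, in the sense of convergence almost everywhere, is proved in \cite{CDSW}, and the sonic curves of smooth flows are studied in \cite{WX}.

The closest predecessors of Theorem \ref{wall} are the theorems of Friedrichs \cite{F} and of Morawetz and Kolodner \cite{MK}; see also \cite{NT}. They use the hodograph plane to exclude the appearance of a limiting line in the supersonic zone at a profile of finite curvature. Manwell \cite{Man} found a different singularity, with infinite acceleration. We know of no earlier interior estimate for arbitrary smooth solutions which is valid on both sides of the sonic line.

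The proofs use three known ideas. The first is the method of Lax, including the observation of \cite{B,BM} that the non-linearity becomes infinite at the sonic line. The second is to follow the larger of the two characteristic derivatives, as in the invariant regions of G.~Chen \cite{C}. The third is Bernstein's method for elliptic gradient bounds. The new point is that a single quantity, the left side of \eqref{est}, obeys a maximum principle on each side of the sonic line, and that on both sides the most singular term has the favourable sign.

We add some remarks and questions.

1. Genuine non-linearity is necessary at every hyperbolic state. If it fails at $U_0$, parametrize the corresponding rarefaction curve by $\varphi$. The characteristic speed along it is $\lambda_0+O(\varphi^2)$. The simple wave with initial data $\varphi=\eps\sin(\eps^{-7/4}x)$ is then smooth for $|t|\le1$ if $\eps$ is small, and its $C^{2/3}$ norm is unbounded as $\eps\to0$. So for the van der Waals law mentioned in \cite{BM}, the bound \eqref{pest} holds on intervals $I$ free of hyperbolic inflection points and fails near such a point.

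2. The absence of closed rarefaction curves is used only in Lemma \ref{lax}. It is automatic if the components of $\{\Delta>0\}$ are simply connected. We do not know whether it can be dropped.

3. Theorem \ref{pthm} removes periodicity from Theorems 1.3 and 1.4 of \cite{BM}. It does not contain their Theorems 1.1 and 1.2, where $u$ may be unbounded.

4. All our estimates are a priori. By the work of Morawetz \cite{Mor}, smooth transonic flows past a profile need not survive a perturbation of the profile. Do the estimates hold for continuous weak solutions? Is there an analogue of Theorem \ref{gas} in space?

Section 2 derives the consequences stated in Theorems \ref{pthm}--\ref{wall} from the estimates. Section 3 sets up the characteristic equations, and Section 4 contains two key lemmas. Theorem \ref{main} is proved in Section 5 for the hyperbolic zone and in Section 6 for the elliptic zone. Section 7 deals with gas flows and Section 8 with the example.

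\section{Reduction of the Liouville theorems to the estimates}

\begin{proof}[Part 1 of Theorem \ref{pthm} implies part 2]
If $\Omega=\R^2$ and $u$ is bounded, then \eqref{pest} gives $u_t=0$ and $\sigma'(u)u_x=0$. So $v$ and $\sigma(u)$ are constant. Since $\sigma$ is constant on no interval, $u$ is constant too.

Let $\sigma=u^2/2$ and $u=o(|t|+|x|^{2/3})$. For $m,T>0$ the pair
\begin{equation}\label{scale}
m^{-1}u(Tt,\sqrt m\,Tx),\qquad m^{-3/2}v(Tt,\sqrt m\,Tx)
\end{equation}
is again a solution. Fix $\delta>0$ and take $m=\delta T$. For large $T$ the first function is bounded by $1$ on the unit disc. Then \eqref{pest} gives $u_t^2+|u|u_x^2\le C\delta^2$ at any given point. Let $\delta\to0$ and conclude as before.
\end{proof}

\begin{proof}[The consequences in Theorems \ref{gas} and \ref{wall}]
Put
$$Q(q)=\int_0^q\min\bigl(1,|1-M^2|^{1/2}\bigr)\,dq\le q .$$
Since $1-M^2$ has a simple zero at $q=1$, the inverses of $Q$ and of the map $\bu\mapsto Q(q)e^{i\theta}$ are H\"older continuous with exponent $2/3$. Irrotationality means $q_n=q\theta_s$, so $|\nabla Q(q)|\le G$ away from stagnation points. Hence a bound on $G$ bounds $q$ in $C^{2/3}$, and also the pressure, which is a Lipschitz function of $q$. A bound on $G$ and $q|\nabla\theta|$ bounds $\bu$ in $C^{2/3}$. If $M\le M_0$, the identity in \eqref{gest} bounds $q|\nabla\theta|$ in terms of $G$. For a closed profile we use Theorem \ref{wall} near the profile and \eqref{gest} away from it. Finally, for $\Omega=\R^2$ the estimate \eqref{gest} shows that $Q(q)e^{i\theta}$ is constant.
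\end{proof}

\section{Preliminaries on the characteristic fields}

In Sections 3--6 the system and $K$ are fixed, and constants depend only on them unless indicated. We write
$$w=\Delta(U),\qquad \cE=|\det DU|+|w|\,|DU|^2,$$
and $c=\sqrt w$ for $w\ge0$, $c=i\sqrt{-w}$ for $w<0$.

A rotation of the $(t,x)$-plane changes neither $w$ nor $\cE$. Near any state we can choose it so that $A$ is invertible. Write $A^{-1}B=mI+\mu N$, where $\mu=1/(2|\det A|)$ and $\operatorname{tr}N=0$. Then $N^2=wI$ and the system becomes
$$TU=N\,XU,\qquad T=-\mu^{-1}(\partial_t+m\partial_x),\quad X=\partial_x .$$
We have $[T,X]=\alpha(XU)T+\beta(XU)X$ with $\alpha=d\log\mu$ and $\beta=dm/\mu$.

Where $w\ne0$, choose $1$-forms $\omega_\pm$ with $\omega_\pm N=\pm c\,\omega_\pm$, complex conjugate to each other if $w<0$. Let $r_\pm$ be the dual basis, and put
$$a_\pm=\omega_\pm(XU),\qquad L_\pm=T\mp cX,\qquad Y_\pm=\mp2c\,r_\mp .$$
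The fields $L_\pm$ are the characteristic directions, with speeds $\lambda_\pm=m\pm\mu c$. Since $XU=a_+r_++a_-r_-$,
\begin{equation}\label{LU}
L_\pm U=a_\mp Y_\pm .
\end{equation}
Insert $\omega_+(TU)=ca_+$ in the identity
$$T\bigl(\omega_+(XU)\bigr)-X\bigl(\omega_+(TU)\bigr)=d\omega_+(TU,XU)+\omega_+([T,X]U).$$
This gives the classical equation
\begin{equation}\label{ric}
L_+a_+=a_+(ka_++la_-),
\end{equation}
where
\begin{align*}
k&=(dc+c\alpha+\beta)(r_+)=\mu^{-1}d\lambda_+(r_+),\\
l&=(dc+c\alpha+\beta)(r_-)+2c\,d\omega_+(r_+,r_-).
\end{align*}
For $w>0$, genuine non-linearity means $k\neq0$. The equation for $a_-$ is obtained by changing the sign of $c$, and we shall treat only the family $+$.

For a $C^1$ solution the identity above holds in the sense of distributions. So $\partial_ta_++\partial_x(\lambda_+a_+)$ is a continuous function where $w>0$, and $\lambda_+$ is $C^1$. Integrating between two neighbouring characteristics and letting them merge, we see that $a_+$ is $C^1$ along characteristics and satisfies \eqref{ric}; compare \cite{HW}. Where $w<0$, a $C^1$ solution is $C^\infty$ by elliptic regularity.

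A small neighbourhood of a state, together with the above choices, will be called a \emph{chart}. Near a sonic state we make a special choice. There genuine non-linearity says that $N\ne0$ and that $dw$ does not vanish on $\ker N=\operatorname{im}N$. So $dw$ and $\omega=dw\circ N$ form a coframe. Let $e,e'$ be the dual frame and take $\omega_\pm=\omega\pm c\,dw$. With $b=Tw$ and $y=Xw$ we get
\begin{equation}\label{frame}
TU=be+wye',\quad XU=ye+be',\quad a_\pm=b\pm cy,\quad Y_\pm=e\mp ce'.
\end{equation}
In particular $Y_\pm w=1$. Moreover $r_\pm=\frac12(e'\pm e/c)$ and $d\omega_\pm=d\omega$, so
\begin{equation}\label{kl}
k=\frac1{4w}+\frac{k_1}{c},\qquad l=-\frac1{4w}+\frac{l_1}{c},
\end{equation}
where $k_1,l_1$ are polynomials in $c$ with coefficients smooth in $U$. We call these charts \emph{sonic}. In them $\cE$ is comparable to $b^2+|w|y^2$.

We fix finitely many charts covering $K$, with estimates valid up to their boundaries, and $\delta_0\in(0,1)$ such that the sonic charts cover $K\cap\{|w|\le\delta_0\}$. In every chart $\cE$ is comparable to $|a_+|^2+|a_-|^2$. Also $\det DU$ is $a_+a_-$ times a smooth function of $U$ without zeros.

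Where $w>0$, the matrix $DU$ splits uniquely as $S_++S_-$, with $S_\pm$ taking values in the line of $r_\pm$. Explicitly, $S_\pm=a_\pm r_\pm\otimes(dx-\lambda_\pm dt)$. The quantities
$$G_\pm=\sqrt w\,|S_\pm|$$
do not depend on the chart, apart from their order. In a sonic chart
\begin{equation}\label{Gpm}
G_\pm=|a_\pm|\,F(U,\pm c)
\end{equation}
with a smooth positive function $F$. So $\cE$ is comparable to $G_+^2+G_-^2$, and $G_\pm\le C|DU|$.

\section{The key lemmas}

Let $B_R$ be the closed disc of radius $R$ about the origin. By translation and scaling, it is enough to prove that $\cE(0)\le C$ for all solutions with values in $K$ defined near $B_4$. We fix such a solution.

\begin{lemma}\label{lax}
For each $\delta>0$ there is $C_\delta$ such that $G_\pm\le C_\delta$ at all points of $B_3$ where $w\ge\delta$.
\end{lemma}

\begin{proof}
We first bound the length of an arc of a rarefaction curve lying in $K$. The two families are distinguished globally by the way $P(U,\xi)$ changes sign as $\xi$ turns counterclockwise. Each is oriented by genuine non-linearity, since the characteristic direction turns monotonically along it. So they are the orbits of two unit vector fields on $\{\Delta>0\}$. If the compact set $K\cap\{w\ge\delta_0\}$ contained arbitrarily long arcs, it would contain a half-orbit. By the Poincar\'e--Bendixson theorem it would then contain a closed orbit, which is excluded. In $K\cap\{0<w\le\delta_0\}$ we have $Y_\pm w=1$ and $|Y_\pm|\le C$, so $w$ is monotone along the arc, at a rate bounded below. Hence an arc in $K$ consists of a middle part of bounded length and at most two end parts, on which length is comparable to $|dw|$.

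Now take a point of $B_3$ with $w\ge\delta$ and $G_+>0$. Parametrize the $+$ characteristic through it by arc length $s$. By \eqref{ric}, $G_+$ does not vanish on it. By \eqref{LU} and \eqref{ric},
\begin{equation}\label{inv}
\frac{d}{ds}\log G_+=\pm k_0(U)G_++\vartheta\Bigl(\frac{dU}{ds}\Bigr),
\end{equation}
where $k_0\ge1/C$ and $\vartheta$ is a linear form on the line of $r_-$, depending continuously on $U$. The two terms on the right are the contributions of $S_+$ and $S_-$. These can be prescribed independently at a point, so the terms do not depend on the chart. By \eqref{kl} and \eqref{Gpm},
$$\vartheta=-\frac{dw}{4w}+O(w^{-1/2}).$$
Orient the characteristic so that the sign in \eqref{inv} is $+$. Follow it from $s=0$ as long as $s\le1$ and $w>0$.

By \eqref{LU}, the state $U(s)$ moves, possibly back and forth, along one rarefaction curve. This curve is not closed. So $H(s)=\int_0^s\vartheta(U')\,ds$ is the integral of $\vartheta$ over the arc from $U(0)$ to $U(s)$, which lies in $K$. By the first paragraph,
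$$H(s)=\tfrac14\log\frac{w(0)}{w(s)}+O(1).$$
The function $W=G_+e^{-H}$ satisfies
$$W'=k_0e^HW^2\ge W^2/C_\delta .$$
In particular $G_+(s)\ge G_+(0)e^{H(s)}$. Since $G_+\le C|DU|$ is bounded on $B_4$, it follows that $w(s)$ cannot tend to zero. So the characteristic exists for $0\le s\le1$. Integrating $(1/W)'\le-1/C_\delta$ gives $G_+(0)=W(0)\le C_\delta$.
\end{proof}

The second lemma is the elliptic counterpart of \eqref{ric}. For $w<0$ we write $a,L,Y$ for $a_+,L_+,Y_+$. Then $a_-,L_-,Y_-$ are their complex conjugates, and $Y,\bar Y$ are linearly independent. Equations \eqref{LU} and \eqref{ric} read
\begin{equation}\label{cplx}
LU=\bar aY,\qquad La=a(ka+l\bar a),
\end{equation}
where $k$, $l$ and the components of $L$ and $Y$ are functions of $U$. Near a point where $a\neq0$ we can use $U$ as coordinates, and then $Y=L/\bar a$. The field $[Y,\bar Y]$ is purely imaginary, so
$$[Y,\bar Y]=\bar\nu\bar Y-\nu Y$$
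for some function $\nu(U)$. Put $\zeta=a/\bar a$ and $j=k\zeta+l$. For real $\psi$ define
$$\cM\psi=\bar YY\psi-\nu Y\psi-2\Re(k\zeta\,\bar Y\psi).$$
This is a real elliptic operator without a term of order zero. So $\cM\psi\le0$ at an interior maximum of $\psi$.

\begin{lemma}\label{ell}
Equations \eqref{cplx} imply
\begin{equation}\label{Ma}
\cM\log|a|^2=2\Re\bigl[\zeta\,\bar Yk+\bar Yl-\nu j-2k\zeta\bar j\,\bigr].
\end{equation}
For a function $\psi(t,x)$ they imply
\begin{equation}\label{Mpsi}
|\cM\psi|\le \frac{|L|^2|D^2\psi|}{|a|^2}+\Bigl(|\bar YL|+\bigl(3|k|+|l|+|\nu|\bigr)|L|\Bigr)\frac{|D\psi|}{|a|},
\end{equation}
where $\bar YL$ is the derivative of the vector $L(U)$ along $\bar Y$.
\end{lemma}

\begin{proof}
We have $Y\log a=j$ and $\bar Y\log\bar a=\bar j$. Hence
$$\bar Y\zeta=\zeta\bigl(\bar Y\log|a|^2-2\bar j\bigr).$$
The operator $\bar YY-\nu Y$ is real, so its value on $\log|a|^2$ is $2\Re(\bar Yj-\nu j)$. Substituting $\bar Yj=\zeta\bar Yk+\bar Yl+k\bar Y\zeta$ gives \eqref{Ma}. Next, $Y\psi=D\psi(L)/\bar a$, and so
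$$\bar YY\psi=-\bar j\,Y\psi+|a|^{-2}D^2\psi(\bar L,L)+\bar a^{-1}D\psi(\bar YL).$$
This gives \eqref{Mpsi}.
\end{proof}

\section{Hyperbolic part of the proof of Theorem \ref{main}}

The constant in Lemma \ref{lax} degenerates as $\delta\to0$. We now remove this defect.

\begin{theorem}\label{hyp}
At all points of $B_2$ where $w\ge0$ we have $\cE\le C$.
\end{theorem}

\begin{proof}
Let $\eta=9-t^2-x^2$ and $0<\eps\le1/8$. Let $\Lambda$ be a large constant, fixed below, and choose $\delta\le\delta_0$ with $\Lambda\sqrt\delta\le1/4$. On $B_3$ consider
$$\Phi=\eta\,w^\eps e^{\Lambda\sqrt w}\max(G_+,G_-),$$
extended by zero where $w\le0$. This function is continuous. Suppose that its maximum is positive. If $w\ge\delta$ at the maximum point, then Lemma \ref{lax} bounds $\Phi$.

Otherwise we use a sonic chart, and we may assume $G_+\ge G_-$ at this point. By \eqref{Gpm},
\begin{equation}\label{cmp}
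|a_-|\le(1+Cc)|a_+| .
\end{equation}
The function $\eta w^\eps e^{\Lambda\sqrt w}G_+$ also has a maximum here, so its derivative along $L_+$ vanishes. We have $L_+w=a_-$ and $L_+\log F(U,c)=O(|a_-|/c)$. Using \eqref{ric} and \eqref{kl}, we get
$$
0=\frac{a_+-a_-}{4w}+ga_-+O\Bigl(\frac{|a_+|}{c}\Bigr)+\frac{L_+\eta}{\eta},
\qquad g=\frac\eps w+\frac{\Lambda}{2c}\le\frac1{4w}.
$$
The constant in $O(\cdot)$ does not depend on $\Lambda$, $\delta$ or $\eps$. The first two terms add up to
$$ga_++\Bigl(\frac1{4w}-g\Bigr)(a_+-a_-).$$
By \eqref{cmp}, $(a_+-a_-)\operatorname{sgn}a_+\ge-Cc|a_+|$. Multiplying the equation by $\operatorname{sgn}a_+$ therefore gives
$$\Bigl(\frac\Lambda2-C_1\Bigr)\frac{|a_+|}{c}\le\frac{|L_+\eta|}{\eta},$$
with $C_1$ independent of $\Lambda$. Take $\Lambda=2C_1+2$. Then $\eta|a_+|\le C$.

In both cases $\Phi\le C$, uniformly in $\eps$. Letting $\eps\to0$ proves the theorem at points where $w>0$.

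At a point with $w=0$, the quantity $\cE$ is comparable to $b^2=(Tw)^2$. If $b=0$ there is nothing to prove. If $b\ne0$, the point is a limit of points with $w>0$, and the bound follows by continuity.
\end{proof}

\section{Elliptic case}

Let $J=|\det DU|$. In the elliptic zone $J$ is comparable to $\cE$ and to $|a|^2$, and $\log J-\log|a|^2$ is a smooth function of $U$ in each chart. We shall find a continuous function $f$ on $K\cap\{w\le0\}$, of class $C^2$ for $w<0$, such that
\begin{equation}\label{sub}
\cM\bigl(\log J+f(U)\bigr)\ge |w|^{-3/2}/C
\end{equation}
wherever $w<0$ and $J\ne0$. Here $\cM$ is taken in a sonic chart if $|w|\le\delta_0$, and in any of our charts otherwise.

In a sonic chart $Y=e-ce'$ and $\bar Y=e+ce'$. Hence
$$[Y,\bar Y]=c^{-1}e'+2c[e,e'],\qquad \nu=\frac1{2w}+O(1).$$
By \eqref{kl}, $j=(\zeta-1)/(4w)+O(|w|^{-1/2})$. Up to errors $O(|w|^{-3/2})$ we get
$$\zeta\bar Yk+\bar Yl=\frac{1-\zeta}{4w^2},\qquad \nu j=\frac{\zeta-1}{8w^2},\qquad 2k\zeta\bar j=\frac{1-\zeta}{8w^2}.$$
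Also $\cM h=O(|w|^{-1})$ for every smooth function $h(U)$. So \eqref{Ma} yields
\begin{equation}\label{MJ}
\cM\log J=\frac{1-\Re\zeta}{2w^2}+O(|w|^{-3/2})\ge-C|w|^{-3/2}.
\end{equation}
Similarly,
$$\cM w=-\nu-2\Re(k\zeta)=\frac{1+\Re\zeta}{2|w|}+O(|w|^{-1/2})\ge-C_2|w|^{-1/2}.$$
In both formulas the leading term is non-negative because $|\zeta|=1$.

Fix $\delta\le\delta_0$ with $C_2\sqrt\delta\le1/4$, and put $\phi(w)=(\sqrt\delta-\sqrt{-w})_+^3$. For $w<0$ this function is $C^2$, and $\phi''\ge\phi'/(2|w|)\ge0$. Since $Yw=1$,
$$\cM\phi=\phi''+\phi'\cM w\ge\frac{\phi'}{4|w|}=\frac{3\,(\sqrt\delta-\sqrt{-w})_+^2}{8|w|^{3/2}} .$$
So $\cM\phi\ge0$ everywhere, and $\cM\phi\ge|w|^{-3/2}/C$ for $|w|\le\delta/2$.

For $|w|\ge\delta/2$ the right side of \eqref{Ma} is bounded, and so are $\cM\log J$ and $\cM U^1$. Also $|YU^1|\ge1/C$ there, because $Y$ and $\bar Y$ are independent. After a translation we may assume $U^1\ge0$ on $K$. Since
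$$\cM e^{\Lambda_1U^1}=e^{\Lambda_1U^1}\bigl(\Lambda_1^2|YU^1|^2+\Lambda_1\cM U^1\bigr),$$
we can fix $\Lambda_1$ so large that $\cM(\log J+e^{\Lambda_1U^1})\ge1$ for $|w|\ge\delta/2$. For $|w|\le\delta/2$ the same expression is at least $-C|w|^{-3/2}$, by \eqref{MJ}. Hence $f=e^{\Lambda_1U^1}+\Lambda_2\phi(w)$ satisfies \eqref{sub} if $\Lambda_2$ is large.

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\eta=4-t^2-x^2$. Consider a positive maximum of $\eta^2Je^{f(U)}$ on the compact set $B_2\cap\{w\le0\}$. If $w=0$ at the maximum point, Theorem \ref{hyp} bounds the maximum. Otherwise $\cM(\log J+f+2\log\eta)\le0$ there. By \eqref{sub} and \eqref{Mpsi},
$$|w|^{-3/2}\le\frac C{|w|}\Bigl(\frac1{\eta|a|}+\frac1{\eta^2|a|^2}\Bigr).$$
As $|w|$ is bounded on $K$, this gives $\eta|a|\le C$. So $\cE(0)\le C$ if $w(0)\le0$. Together with Theorem \ref{hyp} this proves \eqref{est}.
\end{proof}

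\begin{proof}[Proof of Theorem \ref{holder}]
We may take $R=1$. Then $\cE\le C$ on the unit disc. In a chart which is not sonic, this bounds $|DU|$. In a small sonic chart choose a function $\varphi$ such that $d\varphi$ is a non-zero multiple of $\omega$. By \eqref{frame}, the map $\Psi=(w|w|^{1/2},\varphi)$ satisfies $|D(\Psi\circ U)|\le C\sqrt\cE$. Its inverse is H\"older continuous with exponent $2/3$. So the required inequality holds along any segment whose image stays in one chart. Every ball of some fixed radius centred in $K$ lies in a chart. By continuity the inequality therefore holds for all segments shorter than a fixed constant, and then for all segments. For a solution on $\R^2$, let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem \ref{pthm}]
Here $P=\xi_1^2+\sigma'\xi_2^2$ and $\Delta=-4\sigma'$, and the assumption on $\sigma$ is genuine non-linearity. The proof of Theorem \ref{main} applies to $K=I\times\R$. Indeed, the charts can be taken to be strips in which all data are independent of $v$. The rarefaction curves $dv=\pm\sqrt{-\sigma'}\,du$ have bounded length in $K$, and the weight $f$ depends only on $U^1=u$. Finally $\det DU=-(u_t^2+\sigma'u_x^2)$, so $u_t^2+|\sigma'|u_x^2\le\cE$.
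\end{proof}

\section{Gas flows: proof of Theorems \ref{gas} and \ref{wall}}

To be uniform up to vacuum and up to a wall, we need the exact form of \eqref{ric}. It is a version of the known characteristic decompositions; compare \cite{LZZ}.

In this section $w=M^2-1$, and $c$ is again its real or imaginary square root. Where $q\ne0$ put $\tau=\log q$, and let a prime denote $d/d\tau$. Then $(\log M)'=1+\kappa M^2$ and $(\log\rho)'=-M^2$. The equations of the flow are
$$\tau_n=\theta_s,\qquad\theta_n=w\tau_s .$$
Put $b=\theta_s$, $y=\tau_s$, $a_\pm=b\pm cy$ and $L_\pm=\partial_n\mp c\,\partial_s$. Then $G^2=q^2(b^2+|w|y^2)$, and the identity in \eqref{gest} follows. We also have
$$L_\pm\tau=a_\mp,\qquad L_\pm\theta=\mp c\,a_\mp .$$
Let $\varpi=\int c\,d\tau$ be the Prandtl--Meyer function. Then $\nabla(\theta\pm\varpi)=a_\pm(e_s\pm ce_n)$, so the fields $a_\pm L_\pm$ are divergence free. Since $\operatorname{div}e_s=wy$ and $\operatorname{div}e_n=-b$, we obtain $L_+a_+=a_+\bigl(b+cy(w+c'/c)\bigr)$. That is,
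\begin{equation}\label{gric}
L_\pm a_\pm=a_\pm\bigl(ka_\pm+(1-k)a_\mp\bigr),\qquad k=\frac{(1+\kappa)M^4}{2w},
\end{equation}
and $c'/c=2k-M^2$. As in Section 3, this is valid for $C^1$ flows.

\subsection{The supersonic zone, away from walls}
Here $|L_\pm|=M$ and $|\nabla(\theta\pm\varpi)|=M|a_\pm|$. We claim that
\begin{equation}\label{sup}
|\nabla(\theta\pm\varpi)|\le\frac{\max(1,1/\kappa)}{d_\Omega}.
\end{equation}
Let $B_R\subset\Omega$ and $0<\eps<1/2$. Put $\eta=R-|z|$ and
$$\Phi=\eta e^f\max(|a_+|,|a_-|),\qquad f=\log M+\eps\log(w/M^2),$$
with $\Phi=0$ where $w\le0$. At a positive maximum of $\Phi$ assume $|a_+|\ge|a_-|$. With $g=1+f'$, equation \eqref{gric} gives
$$\bigl|L_+\log(e^f|a_+|)\bigr|=|ka_++(g-k)a_-|\ge\min(g,2k-g)\,|a_+|.$$
Now
$$g=2+\kappa M^2+2\eps\Bigl(\kappa+\frac{1+\kappa}w\Bigr),\qquad 2k=(1+\kappa)\Bigl(M^2+1+\frac1w\Bigr).$$
So $g\ge\kappa M^2$ and $2k-g\ge w+(1-2\eps)\kappa$. Both are at least $(1-2\eps)\min(1,\kappa)M^2$. At the maximum the derivative above is at most $M/\eta$, because $\eta$ is $1$-Lipschitz. Hence $\Phi\le\max(1,1/\kappa)/(1-2\eps)$. Letting $\eps\to0$ gives \eqref{sup}.

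The left side of \eqref{gest} equals $q^2(|\nabla\theta|^2+|\nabla\varpi|^2)$ for $M>1$, so \eqref{gest} holds there. At a sonic point $G=|b|=|\tau_n|$. If this is non-zero, the point is a limit of supersonic points. So \eqref{gest} holds for all $M\ge1$.

\subsection{The subsonic zone, away from walls}
Here $k<0$, $q<1$, and $J=|\det D\bu|=G^2=q^2|a|^2$. Lemma \ref{ell} applies with
$$U=(\tau,\theta),\quad Y=\partial_\tau-c\,\partial_\theta,\quad l=1-k,\quad \nu=c'/c=2k-M^2 .$$
First,
$$\cM\tau=-\nu-2k\Re\zeta=M^2+2|k|(1+\Re\zeta),\qquad \cM q=q(1+\cM\tau)\ge q.$$
Next, $k'/k=4(1+\kappa M^2)-2\nu$, so \eqref{Ma} gives
\begin{align*}
\cM(\log|a|^2-2\tau)&=2(1-\Re\zeta)(\nu k-k'-2k^2)\\
&=2(1-\Re\zeta)\,|k|\,\bigl(4|k|+3M^2+4+4\kappa M^2\bigr)\\
&\ge8|k|(1-\Re\zeta).
\end{align*}
Since $\log J=(\log|a|^2-2\tau)+4\tau$, we obtain
$$\cM(\log J+q)\ge16|k|+q .$$
In \eqref{Mpsi} we have $|L|^2\le2$, $|\bar YL|\le|\nu|+2$, $|\nu|\le2|k|+1$ and $1/|a|=q/G$. So
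$$|\cM\psi|\le C(|k|+q)\Bigl(\frac{|D\psi|}G+\frac{|D^2\psi|}{G^2}\Bigr).$$
Consequently, for smooth $\psi$, an interior subsonic maximum of
$$\Phi=\log J+q+\psi$$
with $q\ne0$ satisfies
\begin{equation}\label{intmax}
G^2\le C\bigl(|D\psi|^2+|D^2\psi|\bigr).
\end{equation}
A maximum cannot be a stagnation point. Indeed $D\bu$ would be invertible there. Along any regular curve through the point, $q$ would then have a corner pointing downwards, while the other terms of $\Phi$ are smooth.

Now let the flow be defined near $B_2$. Take $\psi=2\log\eta$ with $\eta=1-|z|^2$, and maximize $e^\Phi$ over $B_1\cap\{M\le1\}$. At a sonic maximum $G\le C$ by the previous subsection. At a subsonic maximum $\eta G\le C$ by \eqref{intmax}. So $G(0)\le C$ if $M(0)\le1$. Scaling completes the proof of Theorem \ref{gas}. \qed

\subsection{The supersonic zone at a wall}
By Theorem \ref{gas}, it suffices to prove Theorem \ref{wall} near a point of $\Gamma$. Use coordinates $(\ell,h)$ centred at this point, where $\ell$ is arc length along $\Gamma$ and $h\ge0$ is the distance to $\Gamma$. Let
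$$\eta=1-(\ell^2+h^2)/R^2$$
on a small half-disc of radius $R$. Constants may now depend on $\gamma$, $\Gamma$ and $R$.

Let $V$ be the unit tangent of $\Gamma$ times its signed curvature, extended independently of $h$. It does not depend on the orientation of $\Gamma$. Put $\chi=V\cdot e_s$ and $\tilde a_\pm=a_\pm-\chi$. The wall is a streamline, so $b=\chi$ on it. Hence
\begin{equation}\label{refl}
\tilde a_+=-\tilde a_-\quad\text{on }\Gamma.
\end{equation}
Also $|L_\pm\chi|\le CM(1+|a_\mp|)$. For $0<\eps\le1/32$ consider
$$\Phi=\eta e^fZ,\qquad Z=\max(|\tilde a_+|,|\tilde a_-|),\qquad f=-\frac1{8M}+\eps\log\frac w{M^2},$$
with $\Phi=0$ where $w\le0$. We have $k\ge2$ and $k\ge(1+\kappa)M^2/2$. So
$$g=1+f'=1+\frac{1+\kappa M^2}{8M}+\frac{2\eps(1+\kappa M^2)}{w}$$
satisfies
$$\frac{\kappa M}8\le g\le\frac k2+\frac k4+4\eps k\le\frac78k .$$

Suppose that $Z=|\tilde a_+|\ge1+8\max|V|$ at some point, and let $\varsigma=\operatorname{sgn}\tilde a_+$. Then $a_+/\tilde a_+\ge7/8$ and $\varsigma(a_+-a_-)\ge0$. By \eqref{gric},
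$$L_+\log(e^f|\tilde a_+|)=\frac{a_+}{\tilde a_+}\,k(a_+-a_-)+ga_-+\frac{\chi a_--L_+\chi}{\tilde a_+}.$$
The last term is $O(M)$. Therefore
\begin{equation}\label{grow}
\varsigma L_+\log(\eta e^f|\tilde a_+|)\ge g|a_+|-\frac{CM}\eta\ge M\Bigl(\frac{7\kappa}{64}Z-\frac C\eta\Bigr).
\end{equation}
The same holds for the other family.

Consider a maximum of $\Phi$ at which $Z\ge1+8\max|V|$. If it is interior, the left side of \eqref{grow} vanishes for the family that realizes $Z$. If it lies on $\Gamma$, then by \eqref{refl} both families realize $Z$, with opposite signs $\varsigma$. The vectors $\varsigma L_+$ and $-\varsigma L_-$ have opposite non-zero normal components, so one of them points into $\Omega$. For that family the left side of \eqref{grow} is non-positive. In either case $\eta Z\le C$.

Since $e^f\le1$, we have shown that $\Phi\le C$. Letting $\eps\to0$ gives $\eta G\le C$ where $M>1$. This extends to interior sonic points as before. At sonic points of the wall, $G=|b|$ is the absolute value of the curvature.

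\subsection{The subsonic zone at a wall}
Halve $R$, so that $G\le C$ at all sonic points of the closed half-disc. Near a subsonic point of $\Gamma$ the velocity potential solves an elliptic Neumann problem, so the flow is smooth up to the wall \cite{GT}. Maximize $e^\Phi$ over the part of the half-disc where $M\le1$, with
$$\Phi=\log J+q+\psi,\qquad\psi=\Lambda h+2\log\eta .$$
Sonic maxima are already controlled, and stagnation points are excluded as before. Interior subsonic maxima satisfy $\eta G\le C(\Lambda)$ by \eqref{intmax}. It remains to consider a subsonic maximum on $\Gamma$ with $q\ne0$.

Divide \eqref{gric} by $a$ and take the real part. As $c$ is imaginary, this gives $\partial_n\log|a|=b+\Re(c\,a_s/a)$. Since $a=b+cy$, it follows that
$$(y\partial_n+b\partial_s)\log|a|=by+\Re a_s=by+b_s .$$
Also $(y\partial_n+b\partial_s)\tau=2by$. At the maximum $\Phi_s=0$, and hence
\begin{equation}\label{normal}
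y(\Phi_n-\psi_n)=(6+2q)by+2b_s+b\psi_s .
\end{equation}
On $\Gamma$, $|b|$ and $|b_s|$ are the absolute values of the curvature and of its derivative. Moreover $|\psi_s|\le C/\eta$ and $\partial_h\psi=\Lambda$ there. We have $y^2\ge G^2-b^2$. So if $\eta^2G^2\ge1+\max|V|^2$, then $\eta|y|\ge1$, and \eqref{normal} gives
$$\partial_h\Phi\ge\Lambda-C_3,$$
with $C_3$ independent of $\Lambda$. For $\Lambda=C_3+1$ this is impossible at a maximum. Thus $\eta G\le C$ in all cases, and Theorem \ref{wall} is proved. \qed

\section{An entire solution of mixed type}

We prove part 3 of Theorem \ref{pthm}. For $\sigma=u^2/2$, the inverse of a diffeomorphism $(u,v)\mapsto(t,x)$ solves \eqref{psys} if
\begin{equation}\label{hod}
x_u=u\,t_v,\qquad x_v=-t_u .
\end{equation}
The Jacobian of the map is then $-(t_u^2+ut_v^2)$.

We build such a map from a complex level of the cubic integral. For real $u,v$ the equation
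$$\tfrac13p^3+up+v=i$$
has no real roots. So the number of its roots in the lower half-plane is constant. It equals one, as we see at $u=v=0$. This root $p(u,v)$ is therefore simple and real analytic on $\R^2$, with
$$p_u=-\frac p{p^2+u},\qquad p_v=-\frac1{p^2+u}.$$
The pairs $(t,x)=(p,-\frac12p^2-u)$ and $(t,x)=(-u,v)$ both solve the linear system \eqref{hod}. Hence so does
$$t=-u+\Im p,\qquad x=v-\tfrac12\Im p^2 .$$

For $u=-c^2\le0$ we have $p_u\pm cp_v=-1/(p\mp c)$, which has negative imaginary part. So $t_u\pm ct_v<-1$, and $t_u^2+ut_v^2>1$. The imaginary part of the cubic equation reads
\begin{equation}\label{im}
\tfrac13(\Im p)^2=(\Re p)^2+u+1/|\Im p| .
\end{equation}
For $u>0$ it gives $|p|^2>u$, and so
$$\Im p_u=\frac{(|p|^2-u)\Im p}{|p^2+u|^2}<0 .$$
Thus $t_u<-1$ and $t_u^2+ut_v^2>1$ in this case too. The map is a local diffeomorphism.

Put $\varrho=1+|u|^{1/2}+|v|^{1/3}$. Then $|p|\le C\varrho$, so $|u|\le|t|+C\varrho$ and $|v|\le|x|+C\varrho^2$. Hence
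\begin{equation}\label{growth}
\varrho\le C\bigl(1+|t|^{1/2}+|x|^{1/3}\bigr).
\end{equation}
So the map is proper, and it is a diffeomorphism of $\R^2$. Its inverse is a real analytic solution of \eqref{psys} with $u=O(1+|t|+|x|^{2/3})$. By \eqref{im}, $t(0,v)$ is unbounded in $v$. Hence $t_v\not\equiv0$, which means $u_x\not\equiv0$.

Choose two points with $u(t_0,x_0)\ne u(t_0,x_1)$, and apply the scaling \eqref{scale} with $m=T\to\infty$. By \eqref{growth} the rescaled solutions are uniformly bounded on $B_2$. Their first components differ by a fixed multiple of $T^{-1}$ at two points of $B_1$ whose distance is a fixed multiple of $T^{-3/2}$. So they are unbounded in $C^\alpha(B_1)$ for every $\alpha>2/3$. \qed

\end{document}
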